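# Hyperelliptic curves and the residue fields of their points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mazur and Rubin asked whether a curve over a number field is determined, up to geometric isomorphism, by the fields that its algebraic points generate. We prove that it is whenever the curve is hyperelliptic of genus at least 2, and in particular for every curve of genus 2. The proof uses only quadratic points, and constructs a morphism of curves by a nonabelian 2-descent. We apply the result to curves of higher gonality, where the fields determine the branch points of the gonal map.

## 1. Introduction

Let $X$ be a curve over a number field $k$. Curves are smooth, projective and geometrically integral throughout. By the theorems of Faltings [Fal83, Fal94], all but finitely many closed points of $X$ are $\mathbb P^1$-parametrized or AV-parametrized [BELOV19, VV26]. Galarraga [Gal26] refined this dichotomy, and described in geometric terms the degrees that occur infinitely often over some extension of $k$. We go in the other direction, and recover the geometry from the points. Degrees carry too little information for this, so we keep the residue fields.

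**Definition 1.0.1** ([MR18]). Let $\mathcal L(X/k)=\{k(x)\mid x\in X(\bar k)\}$. We write $\mathcal L(X/k)\approx\mathcal L(Y/k)$ if the two sets differ in finitely many fields.

Mazur and Rubin asked whether $\mathcal L(X/k)=\mathcal L(Y/k)$, or even $\mathcal L(X/k)\approx\mathcal L(Y/k)$, forces $X_{\bar k}\cong Y_{\bar k}$ [MR18, Question 1.9]. They proved this when one of the curves has genus 0. Kim and Yu [KY26] study elliptic curves, and recover the isogeny class from the fields generated by torsion points. We know of no published answer for a curve of genus at least 2.

**Theorem 1.0.2.** *Let $X/k$ be a geometrically hyperelliptic curve of genus at least 2, and let $Y/k$ be any curve. If $\mathcal L(X/k)\approx\mathcal L(Y/k)$, then $X_{\bar k}\cong Y_{\bar k}$.*

Theorem 1.0.2 is proved in Section 4. It follows from a one-sided statement about quadratic points over a single number field.

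**Theorem 1.0.3.** *Let $K$ be a number field. Let $F\in K[t]$ be squarefree of even degree $r\ge2$ with all of its roots in $K$, and let $X$ be the curve $w^2=F(t)$. Let $Y/K$ be a curve of genus $g\geq2$ such that $Y(K)\ne\emptyset$ and the 2-torsion of its Jacobian is $K$-rational. Assume that $g\ge3$ or $r\le6$. The following are equivalent:*

1. *All but finitely many of the fields $K(\sqrt{F(t)})$, $t\in K$, belong to $\mathcal L(Y/K)$.*
2. *There is a nonconstant $K$-morphism $X\to Y$.*

**Corollary 1.0.4.** *Let $F$ and $\tilde F$ be squarefree polynomials that split over $K$, of even degrees at least 2 and at least 8 respectively. If every square class represented by $F$ is represented by $\tilde F$, then $F=\eta^2\cdot(\tilde F\circ\phi)$ for some $\eta,\phi\in K(t)$.*

The difficulty is that nothing bounds the height of a point of $Y$ over $K(\sqrt{F(t)})$. The $abc$ conjecture would give such bounds, and it has been used to study the fields cut out by a cover in [Gra07, KL19]. Our results are unconditional.

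In Section 2, we choose parameters $t$ for which $F(t)$ has a bounded number of prime factors, with prescribed quadratic residue symbols. In Section 3, we show that the Galois sections of the resulting points of $Y$ converge to an open homomorphism from the pro-2 fundamental group of $X$ to that of $Y$. Mochizuki's theorem [Moc99] then supplies the morphism. When $Y$ has genus 2, the argument also treats the points parametrized by the abelian surface $\operatorname{Pic}^2_Y$.

Several ingredients have earlier sources. Controlling a descent by residue symbols goes back to Rédei. Combining this with auxiliary primes and Kai's theorem on prime values of linear forms [Kai23] is an idea of Koymans and Pagano [KP24], developed also by Zywina [Zyw25]. Our comparison of pro-2 groups through $H^1$ and $H^2$ follows Stallings [Sta65]. The use of Faltings's theorem on finitely many twists is as in [DG95].

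We apply Theorem 1.0.3 to discriminants of covers of higher degree. Let $W_X^d\subset\operatorname{Pic}^d_X$ denote the locus of effective classes.

**Theorem 1.0.5.** *Let $X/k$ be a curve of genus greater than $2(m-1)^2$ such that $X_{\bar k}$ has a simply branched map to $\mathbb P^1$ of degree $m\geq3$. Suppose that $W_X^{2m-1}/\bar k$ contains no positive dimensional abelian translate, as holds when the Jacobian is geometrically simple. If $\mathcal L(Y/k)\approx\mathcal L(X/k)$, then $Y_{\bar k}$ has a simply branched degree-$m$ map to $\mathbb P^1$ with the same branch points. In particular, there are finitely many possibilities for $Y_{\bar k}$.*

We do not remove this finite ambiguity, and we do not settle the question of Mazur and Rubin for non-hyperelliptic curves.

## 2. Parameters with prescribed ramification

Fix $K$, $F$ and $X$ as in Theorem 1.0.3. After rescaling $t$, write $F=c\prod_{i=1}^r(t-e_i)$ with $e_i\in\mathcal O_K$. Fix a finite set $\Sigma$ of primes and a nonempty open set $\Omega\subset\prod_{v\in\Sigma}\mathbb P^1(K_v)$.

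Let $S$ be a finite set of places containing $\Sigma$, the archimedean places, the primes above 2, the primes of norm at most $r$, and the primes at which $c$ or some $e_i-e_j$ with $i\neq j$ is not a unit. We also put in $S$ pairwise disjoint sets $S_1,\dots,S_r$ of further primes, each generating the class group. In particular, $\mathcal O_S$ is a principal ideal domain.

Let $G$ be the Galois group of the maximal pro-2 extension of $K$ unramified outside $S$. It is topologically finitely generated. For a pro-2 group $H$, let $\Phi(H)$ be its Frattini subgroup, and put $\bar H=H/\Phi(H)$.

### 2.1. The pattern of primes

We use a finite index set $T=\bigsqcup_{i=1}^rT_i$ with $T_i=R_i\sqcup Q_i$. The set $R_i$ consists of a distinguished element $P_i$ and some *test* elements. Put $R=\bigcup R_i$ and $Q=\bigcup Q_i$, and let
$$\Lambda=\Big\{\mu\in\mathbb F_2^R \;\Big|\; \textstyle\sum_{p\in R_i}\mu(p)\text{ is independent of }i\Big\}.$$
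The set $Q$ consists of one pair of *partners* $q\in Q_i$, $q'\in Q_j$ for each $\mu\in\Lambda$ and each $i<j$. We call $\mu$ the *label* of $q$ and $q'$, and define vectors in $\mathbb F_2^T$ by
$$\lambda_q=\mu+1_{q'}+1_{P_j},\qquad \lambda_{q'}=\mu+1_q+1_{P_i}.$$
The matrix $(\lambda_q(p))_{p,q\in Q}$ is symmetric with zero diagonal. The sum of $\lambda_q$ over $T_l$ is independent of $l$, and we denote it by $\varepsilon_q$.

An *elliptic family* is an elliptic curve $E/K$ with a function $\varphi\in K(E)^\times$. It *represents* the square classes of the finite nonzero values $\varphi(s)$, for $s\in E(K)$.

**Proposition 2.1.1.** *Given finitely many elliptic families, there are a pattern $T$, a sequence $t_n\in K\cap\Omega$, and for each $n$ an identification of $T$ with a set of primes outside $S$, such that:*

1. *At a prime outside $S$, the point $t_n$ meets $e_i$ if and only if the prime lies in $T_i$, and then it does so with multiplicity one.*
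2. *The test primes do not depend on $n$. For each $i$, the Frobenius elements of the test primes in $T_i$ span $\bar G$.*
3. *For $q\in Q$, the Frobenius element of $q$ in $G$ tends to 1 as $n\to\infty$.*
4. *Let $q\in Q$, and let $f_q$ be a Frobenius element at $q$ fixing $\sqrt{F(t_n)}$. If $z\in K^\times$ has even valuation outside $S\cup T$, then*
$$f_q(\sqrt z)=(-1)^{\sum_{p\in T}\lambda_q(p)v_p(z)}\sqrt z.$$
5. *The square classes of the $F(t_n)$ are distinct, and none is represented by one of the given families.*

We prove two lemmas first.

### 2.2. Prime values and elliptic families

**Theorem 2.2.1** (Kai [Kai23, Theorem 1.1]). *Let $\ell_1,\dots,\ell_r\in\mathcal O_K[x,y]$ have degree 1 and pairwise independent linear parts. Suppose that no prime ideal divides all values of $\prod\ell_i$. Then the sum of $\prod_i\Lambda_K(\ell_i(x,y))$ over the box of size $N$ in $\mathcal O_K^2$ is asymptotic to a positive constant times $N^{2[K:\mathbb Q]}$. Here $\Lambda_K$ is the von Mangoldt function of $K$.*

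Proper prime powers contribute negligibly to this sum, as do pairs for which some ratio $\ell_i/\ell_j$ is a unit. So the $\ell_i$ generate distinct prime ideals infinitely often.

**Lemma 2.2.2.** *Let $\tilde S\supset S$ be finite. For each prime $v\in\tilde S\smallsetminus\bigcup S_i$, fix a nonempty open subset of $\mathcal O_v^2$. There is a pair $(a,b)\in\mathcal O_K^2$ in these open sets such that the elements $a-e_ib$ generate distinct prime ideals of $\mathcal O_{\tilde S}$.*

*Proof.* Shrink the open sets so that each $a-e_ib$ has constant valuation on them. At the primes of $S_i$, we can prescribe any nonnegative valuation for $a-e_ib$ while keeping the other forms units. Do this so that the $\tilde S$-part of the ideal $(a-e_ib)$ is principal, say equal to $(c_i)$.

Choose $(a_0,b_0)\in\mathcal O_K^2$ satisfying all these conditions. Choose $N_0\in\mathcal O_K$ supported on $\tilde S$ and highly divisible by each of its primes. Apply Theorem 2.2.1 to
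$$\big(a_0+N_0x-e_i(b_0+N_0y)\big)/c_i.$$
These polynomials take unit values at the primes of $\tilde S$. They have no fixed prime divisor elsewhere, since the other residue fields have more than $r$ elements. ∎

**Lemma 2.2.3.** *Given finitely many elliptic families, there are a finite set $S'\supset S$ and an integer $\rho$ with the following property. Fix a pattern with $|Q|>\rho$ and finitely many test primes outside $S'$. Then there are a finite Galois extension $K_2/K$, unramified at the test primes, and elements $\theta_q\in\operatorname{Gal}(K_2/K)$ of odd order for $q\in Q$, such that the families represent only finitely many square classes $D$ satisfying:*

1. *$D$ has odd valuation at no more than $|T|$ primes outside $S'$.*
2. *For each $q\in Q$, the class $D$ has odd valuation at a prime outside $S'$ that is unramified in $K_2$ and has Frobenius $\theta_q$.*

*Proof.* Let $K'/K$ be a finite Galois extension over which the zeros and poles of all the functions $\varphi$ are rational. Choose $S'$ so that, outside $S'$, the extension $K'/K$ is unramified, each $E$ has good reduction, and the divisor of each $\varphi$ consists of disjoint horizontal sections. Let $\rho$ be the largest of the numbers $2+\operatorname{rank}E(K')$.

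For a family $(E,\varphi)$, let $s_1,\dots,s_\nu$ be the points where $\varphi$ has odd order. Attach to this family more than $\nu|T|[K':K]$ large rational primes $\ell$. Use different primes for different families, and avoid those below the test primes. Let $K_1$ be generated over $K'$ by all the corresponding groups $E[\ell]$. Let $K_2$ be generated over $K_1$ by the corresponding groups $\frac1\ell E(K')$. Then $\operatorname{Gal}(K_2/K_1)=\prod_\ell A_\ell$, where $A_\ell$ is an $\ell$-group, and we have Kummer pairings
$$\langle\ ,\ \rangle\colon E(K')/\ell E(K')\times A_\ell\to E[\ell].$$
By a theorem of Serre [Win02], the adelic Galois image of the product of the curves $E$ contains the $c_0$-th powers of all homotheties, for some $c_0\geq1$. So for large $\ell$, a central element of $\operatorname{Gal}(K_1/K')$ acts on $E[\ell]$ by a scalar other than 1. Hence $H^1(\operatorname{Gal}(K_1/K'),E[\ell])=0$, and the pairing has trivial left kernel.

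Choose elements $\theta_{q,\ell}\in A_\ell$ independently at random. Suppose that $s\in E(K')$ is congruent to no $s_j$ modulo $\ell E(K')$. The probability that every $q$ admits a $j$ with $\langle s-s_j,\theta_{q,\ell}\rangle=0$ is at most $(\nu/\ell)^{|Q|}$. There are at most $\ell^\rho$ classes $s$, and $|Q|>\rho$. So for large $\ell$, we can choose the $\theta_{q,\ell}$ so that this happens for no such $s$. Put $\theta_q=(\theta_{q,\ell})_\ell$.

Now suppose that $D=\varphi(s)$ satisfies (1) and (2). At a prime of $K_2$ with Frobenius $\theta_q$ given by (2), the point $s$ reduces to some $s_j$. Thus $\langle s-s_j,\theta_{q,\ell}\rangle=0$. It follows that for each attached prime $\ell$, some $s-s_j$ is divisible by $\ell$. More than $|T|[K':K]$ of these primes share the same $j$. Let $N$ be their product, and write $s=s_j+Ns'$ with $s'\in E(K')$.

Consider a prime of $K'$ outside $S'$ and not dividing $N$. There, $s'$ meets at most one of the divisors $E[\ell]\smallsetminus\{0\}$ with $\ell\mid N$. If it meets one, the multiplicity equals that of $s$ along $s_j$. By (1), this multiplicity is odd at no more than $|T|[K':K]$ primes.

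So for some $\ell\mid N$, the value at $s'$ of the division polynomial $\omega_\ell$ has even valuation outside a fixed finite set. Then $s'$ lifts to one of finitely many twists of the double cover $w^2=\omega_\ell$ of $E$. This cover has genus at least 2, so Faltings's theorem leaves finitely many $s'$. ∎

*Proof of Proposition 2.1.1.* Choose test primes outside $S'$ satisfying (2), and enough of them that $|Q|>\rho$. Let $K_2$ and $\theta_q$ be given by Lemma 2.2.3. Exhaust the field with group $G$ by finite Galois extensions $K^{(n)}/K$ containing $K(\sqrt{\mathcal O_S^\times})$. For $p\notin S$, let $\pi_p$ generate $p$ in $\mathcal O_S$. Write $[z/q]\in\mathbb F_2$ for the quadratic residue symbol.

For each $n$, choose the primes $q\in Q$ one at a time, outside $S'$ and different from all primes chosen before. We require that:

- $q$ splits completely in $K^{(n)}$;
- $q$ is unramified in $K_2$ with Frobenius $\theta_q$;
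- $[\pi_p/q]=\lambda_q(p)$ whenever $p$ is a test prime or an earlier element of $Q$.

The first two conditions are compatible because $\theta_q$ has odd order. The third is independent of them, because the fields $K(\sqrt{\pi_p})$ ramify at distinct primes where $K_2K^{(n)}$ does not. So Chebotarev's theorem provides such primes.

Since $q$ splits in $K(\sqrt{\mathcal O_S^\times})$, class field theory shows that some $S$-unit multiple of $\pi_q$ is a square at every place of $S$. Also, $S$-units are squares modulo $q$. Hilbert reciprocity therefore gives $[\pi_p/q]=[\pi_q/p]$ for distinct $p,q\in Q$. By the symmetry of $\lambda$, we get $[\pi_p/q]=\lambda_q(p)$ for all distinct $p,q\in Q$.

Apply Lemma 2.2.2 with the following conditions:

- At $\Sigma$, the ratio $a/b$ lies in $\Omega$.
- At each chosen prime $p\in T_i$, the element $b$ is a unit and $v_p(a-e_ib)=1$.
- At $q\in Q_i$, both $b$ and $(a-e_ib)/\pi_q$ have symbol $\varepsilon_q$.

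Let $t_n=a/b$, and let $P_i$ be the remaining prime factor of $a-e_ib$. Then (1), (2) and (3) hold.

Let $q\in Q_i$. For $l\ne i$, we have $a-e_lb\equiv(e_i-e_l)b \pmod q$, so $a-e_lb$ has symbol $\varepsilon_q$. Up to an $S$-unit, $a-e_lb$ equals $\prod_{p\in T_l}\pi_p$ for every $l$. Comparing with the sum of $\lambda_q$ over $T_l$, we find that $[\pi_{P_l}/q]=\lambda_q(P_l)$ for every $l$. Moreover, $F(t_n)/\pi_q$ has symbol $r\varepsilon_q=0$, so $f_q$ fixes $\sqrt{\pi_q}$. This proves (4).

The primes of $Q$ change with $n$, so each square class occurs only finitely often among the $F(t_n)$. By Lemma 2.2.3, we obtain (5) after passing to a subsequence. ∎

## 3. Quadratic points and fundamental groups

Let $Y$ be as in Theorem 1.0.3, with Jacobian $J$ and a point $y_0\in Y(K)$. Include its primes of bad reduction in $S$. We prove the following refinement of Theorem 1.0.3.

**Theorem 3.0.1.** *Fix finitely many elliptic families. Suppose that all but finitely many of the square classes $F(t)$ with $t\in K\cap\Omega$ either are represented by one of these families or satisfy $K(\sqrt{F(t)})\in\mathcal L(Y/K)$. Then there is a nonconstant $K$-morphism $X\to Y$.*

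We outline the proof. The parameters $t_n$ and the points of $Y$ over $K(\sqrt{F(t_n)})$ give Galois sections, whose joint images converge to a group $H$. We show that $H$ is the graph of a homomorphism. If it were not, the failure would have a leading term in the graded group algebra of $Y$. The pattern of Section 2.1 forces this term to commute with too many elements.

### 3.1. Preliminaries

Let $\Gamma$ be the pro-2 completion of
$$\langle\gamma_1,\dots,\gamma_r\mid\gamma_i^2=\gamma_1\cdots\gamma_r=1\rangle.$$
This is the geometric pro-2 fundamental group of $\mathbb P^1$ with orbifold points of order 2 at the $e_i$. Let $\Delta$ be the geometric pro-2 fundamental group of $Y$.

The group $G_K$ acts trivially on $\bar\Gamma=\mathbb F_2^r/\langle(1,\dots,1)\rangle$ and on $\bar\Delta=J[2]$. Its actions on $\Gamma$ and $\Delta$ are unramified outside $S$ [SGA1, XIII]. So these actions factor through $G$, and the arithmetic fundamental groups have quotients
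$$\Pi=\Gamma\rtimes G,\qquad\Pi_Y=\Delta\rtimes G.$$
The double cover $X\to\mathbb P^1$ defines a character $\chi$ of $\Pi$ with $\chi(\gamma_i)\neq0$. Put $\Pi_X=\ker\chi$.

A point $t\in K$ with $F(t)\ne0$ gives a homomorphism $\sigma_t\colon G_K\to\Pi$ over $G$. We use its standard local description, which follows from Abhyankar's lemma (see [Bec91]). Let $p\notin S$.

- If $t$ meets no $e_i$ at $p$, then $\sigma_t$ is unramified at $p$.
- If $t$ meets $e_i$ with multiplicity one, then, up to conjugacy, $\sigma_t$ maps the decomposition group at $p$ into the decomposition group $\langle\gamma_i\rangle\times G_i$ of $e_i$, and maps inertia onto $\langle\gamma_i\rangle$. Here $G_i\subset\Pi_X$ maps isomorphically to $G$.

Similarly, a point $y\in Y(L)$ gives a homomorphism $G_L\to\Pi_Y$ that is unramified outside $S$. The conjugacy class of the image of a Frobenius element depends only on the reduction of $y$.

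**Theorem 3.1.1** (Mochizuki [Moc99, Theorem A]). *Let $X$ be a smooth variety and $Y$ a hyperbolic curve over a number field $K$. Every open homomorphism over $G_K$ between their geometrically pro-2 fundamental groups is induced, up to conjugacy, by a dominant $K$-morphism $X\to Y$.*

Let $I$ be the augmentation ideal of $\mathbb F_2[[\Delta]]$. Put $\Delta_d=\Delta\cap(1+I^d)$ and $\operatorname{gr}_d=\Delta_d/\Delta_{d+1}$. Then $\bigcap\Delta_d=1$, $[\Delta_d,\Delta_e]\subset\Delta_{d+e}$, and squares of elements of $\Delta_d$ lie in $\Delta_{2d}$. The group $\operatorname{gr}_d$ embeds in the degree-$d$ part of $A=\bigoplus I^d/I^{d+1}$, and commutators correspond to brackets. By [Lab70],
$$A=\mathbb F_2\langle a_1,b_1,\dots,a_g,b_g\rangle\Big/\Big(\sum[a_i,b_i]\Big),$$
where $a_i,b_i$ is any basis of $\operatorname{gr}_1=\bar\Delta$ that is symplectic for the intersection form. The group $\Pi_Y$ acts trivially on $\operatorname{gr}_1$, and hence on $A$.

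**Lemma 3.1.2.** *Let $x,x',x''\in\operatorname{gr}_1$, and let $v,v'\in A$ be homogeneous of the same positive degree.*

1. *If $x\neq0$ and $[x,v]=0$, then $v\in\mathbb F_2[x]$. In particular, if $v$ commutes with two independent elements of $\operatorname{gr}_1$, then $v=0$.*
2. *If $x\cdot x'=1$ and $[x,v]=[x',v']$, then $v$ lies in the subalgebra generated by $x$ and $x'$.*
3. *If $x,x',x''$ are independent, then they generate a free algebra.*

*Proof.* The words not containing $b_2a_2$ form a basis of $A$, because this monomial is a leading term of the relation and does not overlap itself. Multiplication by $a_1$ or $b_1$, on either side, preserves this set of words.

For (2), we may take $x=a_1$ and $x'=b_1$. Expanding $v$ and $v'$ in the basis, we see that $a_1v+b_1v'=va_1+v'b_1$ holds in the free algebra. So the left side is invariant under cyclic rotation of words. All of its words begin with $a_1$ or $b_1$, and hence they contain no other letter. The same argument with $v'=0$ proves (1).

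For (3), extend $x,x',x''$ to a basis, and order it so that a new basis vector is largest. The relation is a nondegenerate alternating tensor. Its leading monomial therefore contains that vector and does not overlap itself. So the words in $x,x',x''$ are independent. ∎

### 3.2. The limit group

Put $\Delta^{(0)}=\Delta$ and $\Delta^{(j+1)}=\Phi(\Delta^{(j)})$. Let $\mathcal Y$ be the set of étale covers $Y'\to Y$ given by open subgroups of $\Pi_Y$ that surject onto $G$ and have index at most $[\Delta:\Delta^{(r+1)}]$. This set is finite.

Suppose that $Y'\in\mathcal Y$ has genus at least 3. Then $W^2_{Y'}$ is not an abelian translate. By Faltings's theorem [Fal94], as in [HS91], all but finitely many quadratic points of $Y'$ are hyperelliptic fibers or lie on one of finitely many elliptic curves in $\operatorname{Sym}^2Y'$. The discriminant along each such curve is an elliptic family. Add all of these families to those of Theorem 3.0.1, and apply Proposition 2.1.1.

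For large $n$, we obtain a point $y_n$ of $Y$ with residue field $L_n=K(\sqrt{F(t_n)})$. Let $\bar y_n$ be its conjugate. After passing to a subsequence, one of the following holds.

- **Case A.** $Y$ is hyperelliptic, and $y_n+\bar y_n$ is a hyperelliptic fiber for every $n$.
- **Case B.** No $y_n+\bar y_n$ is a hyperelliptic fiber.

Let $\psi_n\colon G_{L_n}\to\Pi_Y$ be the homomorphism attached to $y_n$. Let $H_n$ be the image of
$$(\sigma_{t_n},\operatorname{Ind}\psi_n)\colon G_K\to\Pi\times(\Pi_Y\wr\mathbb Z/2).$$
This homomorphism is unramified outside $S\cup T$. Since $\psi_n$ is unramified at $T$, inertia at $p\in T$ has image of order 2. Let $h_{p,n}$ generate this image. Let $f_{p,n}$ be the image of a Frobenius element, in the same decomposition group, that fixes $L_n$.

By compactness, we may pass to a subsequence along which the following hold. There is a closed subgroup $H$ such that, for each open normal subgroup $U$ of the ambient group, $H_nU=HU$ for large $n$. The elements $h_{p,n}$ and $f_{p,n}$ converge to elements $h_p$ and $f_p$ of $H$. In particular, every finite quotient of $H$ is a quotient of $H_n$ for large $n$, and so gives a homomorphism on $G_K$.

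Let $M$ be the kernel of $H\to\Pi$, and let $H_0\subset H$ be the preimage of $\Pi_X$. The $\psi_n$ converge to a homomorphism $\psi\colon H_0\to\Pi_Y$ over $G$. Each $h_p$ is an involution outside $H_0$, and it commutes with $f_p\in H_0$. For $p\in T_i$, it maps to a conjugate of $\gamma_i$. Thus $H$ surjects onto $\bar\Pi$, and hence onto $\Pi$.

Put $h_i=h_{P_i}$. For $p\in T_i$, conjugate the pair $(h_p,f_p)$ by an element of $H_0$ so that
$$m_p:=h_ph_i\in M.$$
For $\mu\in\Lambda$, put $\bar\mu=\sum_p\mu(p)\bar h_p\in\bar H$.

**Lemma 3.2.1.** *The following hold.*

1. *The kernel of $H\to G$ is normally generated by the $h_p$.*
2. *If $q$ and $q'$ are partners with label $\mu$, then $f_q\in M$, and $\bar f_q=\bar m_{q'}+\bar\mu$ in $\bar H$.*
3. *For $q\in Q$, the element $\psi(f_q)$ lies in the closed commutator subgroup of $\Delta$. In Case A, it is trivial.*

*Proof.* Consider a finite quotient of $H$ that kills all the $h_p$. For large $n$, the corresponding homomorphism on $G_K$ is unramified outside $S$, so it factors through $G$. The group $G$ has finitely many homomorphisms to a given finite group. Passing to the limit gives (1).

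For (2), the image of $f_{q,n}$ in $\Pi$ lies in a conjugate of some $G_i$, and its image in $G$ tends to 1. So $f_q\in M$. For large $n$, a quadratic character of $H$ is the Kummer character of some $z\in K^\times$. Its value on $h_p$ is $v_p(z)$ modulo 2. So Proposition 2.1.1(4) gives $\bar f_q=\sum_p\lambda_q(p)\bar h_p$, which is the stated relation.

For (3), note that $y_n\equiv\bar y_n$ modulo the prime above $q$, since $q$ ramifies in $L_n$. In Case A, the point $y_n$ therefore reduces to a Weierstrass point. The Weierstrass points are rational because $J[2]$ is, so their sections factor through $G$. Hence $\psi(f_q)=1$.

In either case, $2(y_n-y_0)$ is congruent modulo $q$ to the class $y_n+\bar y_n-2y_0\in J(K)$. Fix $e\geq1$. The field $K(J[2^e],2^{-e}J(K))$ is a finite 2-extension unramified outside $S$, so $q$ splits completely in it for large $n$. Then $y_n-y_0$ is divisible by $2^{e-1}$ modulo $q$. The $\Delta^{\rm ab}$-component of $\psi_n$ is the Kummer cocycle of $y_n-y_0$. So $\psi(f_q)$ has trivial image in $\Delta^{\rm ab}/2^{e-1}$ for every $e$. ∎

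**Lemma 3.2.2.** *The group $W=M/M^2[M,H]$ maps isomorphically onto the kernel of $\bar H\to\bar\Pi$. It is spanned by the $\bar m_q$ with $q\in Q$ and the $\bar\mu$ with $\mu\in\Lambda$.*

*Proof.* By the five-term exact sequence, the first claim follows if $H^2(\Pi,\mathbb F_2)\to H^2(H,\mathbb F_2)$ is injective. So let $\mathcal E\to\Pi$ be a central extension by $\mathbb Z/2$ to which $H\to\Pi$ lifts. We show that it splits.

Since the $h_p$ are involutions, both lifts of each $\gamma_i$ are involutions. Choosing lifts with product 1 gives a section $\iota\colon\Gamma\to\mathcal E$. Conjugation by an element of $\mathcal E$ changes $\iota$ by a character of $\Gamma$. This defines a homomorphism $\delta\colon\bar G\to\operatorname{Hom}(\Gamma,\mathbb F_2)$.

For a test prime $p\in T_i$, the lifts of $f_p$ and $h_p$ commute, so $\delta(\operatorname{Frob}_p)$ kills $\gamma_i$. These Frobenius elements span $\bar G$, so $\delta=0$. Thus $\iota(\Gamma)$ is normal, and $\mathcal E$ is pulled back from a central extension of $G$.

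That extension comes from a finite quotient of $G$, and it splits over $H$. So it splits over $G_K$. The resulting lift on $G_K$ maps inertia outside $S$ into the central $\mathbb Z/2$. Since $\mathcal O_S$ is principal, we can twist the lift by a quadratic character to make it unramified outside $S$. It then factors through $G$, so the extension splits.

By Lemma 3.2.1(1), the kernel of $\bar H\to\bar\Pi$ consists of the sums $\sum c_p\bar h_p$ for which $\sum_{p\in T_i}c_p$ is independent of $i$. Subtracting suitable elements $\bar m_q$ turns such a sum into some $\bar\mu$. ∎

### 3.3. Lifting to covers of $Y$

Let $N=\psi(H_0)\cap\Delta$. Define $N_0=\Delta$ and $N_{j+1}=N\Phi(N_j)$.

**Lemma 3.3.1.** *We have $\dim N_j/N_{j+1}\le2$ for $0\le j\le r$. In Case B, we have $g=2$ and $N=\Delta$.*

*Proof.* Suppose that $\psi(H_0)$ lies in the group of a cover $Y'\in\mathcal Y$ of genus at least 3. For large $n$, the point $y_n$ lifts to a point of $Y'$ with residue field $L_n$. By Proposition 2.1.1(5), almost all of these lifts give hyperelliptic fibers. So $Y'$ is hyperelliptic. A curve of genus at least 2 dominated by a hyperelliptic curve is hyperelliptic, and the map commutes with the involutions. Hence we are in Case A.

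In Case B, taking $Y'=Y$ therefore shows that $g=2$. If $N\neq\Delta$, then $\psi(H_0)$ lies in a subgroup of index 2. This gives a cover of genus 3, which is again impossible in Case B.

For $j\leq r$, we have $N_{j+1}\supset\Delta^{(r+1)}$. So the group $\psi(H_0)N_{j+1}$ defines a cover $Y'\in\mathcal Y$, and $N_j/N_{j+1}$ acts freely on $Y'_{\bar K}$. If this group had rank at least 3, then $Y'$ would be hyperelliptic by the first paragraph. The hyperelliptic involution has fixed points, so $(\mathbb Z/2)^3$ would embed in $\mathrm{PGL}_2(\bar K)$. This is impossible. ∎

Compose $\psi$ with the projection $\Pi_Y\to\bar\Delta\times G\to\operatorname{gr}_1$ to get a homomorphism $\kappa\colon H_0\to\operatorname{gr}_1$.

**Lemma 3.3.2.** *The homomorphism $\kappa$ extends to $H$. The differences $\kappa(h_p)+\kappa(h_{p'})$ span a subspace $V\subset\operatorname{gr}_1$ of dimension at least 2. In Case B, $V=\operatorname{gr}_1$.*

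*Proof.* The corestriction of $\kappa$ to $H$ takes the value $\kappa(h_p^2)=0$ on $h_p$, so it factors through $G$. For a test prime $p$, its value on $f_p$ is $\kappa(f_p)+\kappa(h_pf_ph_p)=0$. So the corestriction vanishes. This means that $\kappa$ is invariant under conjugation by $H$, and it therefore extends to $H=H_0\rtimes\langle h_1\rangle$.

By Lemma 3.2.1(1), the subspace $V$ is the image of $N$ in $\operatorname{gr}_1$. Now apply Lemma 3.3.1, with $j=0$ for the dimension bound. ∎

We write $\kappa_i=\kappa(h_i)$.

### 3.4. Proof of the main theorem

**Proposition 3.4.1.** *We have $\psi(M)=1$.*

Suppose not, and let $d\ge1$ be the largest integer with $\psi(M)\subset\Delta_d$. Let $\alpha\colon M\to\operatorname{gr}_d$ be the resulting nonzero homomorphism. It is invariant under conjugation by $H_0$.

It is in fact invariant under $H$. Let $\alpha'$ be the sum of $\alpha$ and its conjugate by $H\smallsetminus H_0$. Then $\alpha'$ is $H$-invariant, so it factors through $W$. It kills $m_q$, which is inverted by $h_q$, and it kills $f_q$, which is centralized by $h_q$. These elements span $W$ by Lemmas 3.2.1(2) and 3.2.2. So $\alpha'=0$.

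If $h$ is one of the $h_p$, we can therefore define
$$\beta_h\colon M\to\operatorname{gr}_{d+1},\qquad\beta_h(m)=\psi(m)\,\psi(hmh)\bmod\Delta_{d+2}.$$
We write $\beta_i$ for $\beta_{h_i}$.

**Lemma 3.4.2.** *The function $\beta_h$ factors through $W$, and the following hold.*

1. *If $d\ge2$, then $\beta_h$ is additive. If $d=1$, then $\beta_h(mm')=\beta_h(m)+\beta_h(m')+[\alpha(m),\alpha(m')]$.*
2. *If $h'$ is also one of the $h_p$, then $\beta_{h'}=\beta_h+[\kappa(h)+\kappa(h'),\alpha]$.*
3. *If $q\in Q_i$, then $\beta_i(m_q)=0$ and $\beta_{h_q}(f_q)=0$.*

*Proof.* Statement (1) follows by commuting $\psi(m')$ past $\psi(hmh)$. Their commutator lies in $\Delta_{2d}$, which is contained in $\Delta_{d+2}$ when $d\geq2$.

For $\eta\in H_0$, Lemma 3.3.2 gives $\psi(h\eta h)=\psi(\eta)u$ with $u\in\Delta_2$. We have $[\Delta_2,\Delta_d]\subset\Delta_{d+2}$, and $\Pi_Y$ acts trivially on $\operatorname{gr}_{d+1}$. So $\beta_h(\eta m\eta^{-1})=\beta_h(m)$. Conjugating $m$ by $h$ exchanges the two factors in the definition, which does not change $\beta_h(m)$ either. By this invariance and (1), the function $\beta_h$ is constant on cosets of $M^2[M,H]$.

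For (2), write $h'=\eta h$. Then $\psi(\eta)$ lies in $\Delta$, with class $\kappa(h)+\kappa(h')$. Moreover, $\psi(h'mh')$ is the conjugate of $\psi(hmh)$ by $\psi(\eta)$. This gives the formula.

For (3), we have $h_im_qh_i=m_q^{-1}$, which gives the first equality. The element $\beta_{h_q}(f_q)$ is the class of $\psi(f_q)^2$. By Lemma 3.2.1(3), we have $\psi(f_q)\in\Delta_{\max(d,2)}$, so its square lies in $\Delta_{d+2}$. ∎

*Proof of Proposition 3.4.1.* **First suppose that we are in Case A, or that $d=1$.** By Lemma 3.2.1(3), we have $\alpha(f_q)=0$ for all $q\in Q$. By Lemmas 3.2.1(2) and 3.2.2, every value of $\alpha$ then has the form $\alpha(\bar\mu)$. By Lemma 3.4.2(2) and (3), we also have $\beta_j(f_q)=0$ for all $j$ and $q$.

Given $j$ and $\mu$, choose $q'\in Q_j$ with label $\mu$, and let $q$ be its partner. Then
$$\beta_j(\bar\mu)=\beta_j(\bar f_q+\bar m_{q'})=0.$$
By Lemma 3.4.2(2), every value of $\alpha$ commutes with every $\kappa_i+\kappa_j$.

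If $d\ge2$, then $\kappa$ vanishes on $M$, so the $\kappa_i+\kappa_j$ span $V$. If $d=1$, then $V$ is spanned by these elements together with the values of $\alpha$. In that case, Lemma 3.4.2(1) shows that the values of $\alpha$ also commute with one another. Either way, every value of $\alpha$ commutes with $V$. Since $\dim V\geq2$, Lemma 3.1.2(1) gives $\alpha=0$, a contradiction.

**Now suppose that we are in Case B and that $d\ge2$.** Then $g=2$, so $r\le6$ by hypothesis. The homomorphism $\kappa$ vanishes on $M$, so $\kappa(h_q)=\kappa_i$ for $q\in Q_i$. In particular, $\beta_{h_q}=\beta_i$ and $\beta_i(f_q)=0$.

Fix $i$, and put $x_j=\kappa_i+\kappa_j$ for $j\ne i$. These vectors span the four-dimensional space $\operatorname{gr}_1$, so $r=6$. Their sum is $\sum_l\kappa_l$, which vanishes because $\sum_l\bar h_l\in W$. So any four of the five vectors $x_j$ are independent. Each $x_j$ has intersection number 1 with some other $x_l$, by nondegeneracy. Since $\sum_lx_l=0$, it has intersection number 1 with at least two of them.

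Fix $\mu\in\Lambda$. For $j\ne i$, let $q\in Q_i$ and $q'\in Q_j$ be the partners with label $\mu$, and put $v_j=\alpha(m_{q'})$. By Lemma 3.4.2,
$$\beta_i(\bar\mu)=\beta_i(f_q)+\beta_i(m_{q'})=[x_j,v_j].$$
The left side does not depend on $j$. Choose distinct $l,l'$ with $x_j\cdot x_l=x_j\cdot x_{l'}=1$. By Lemma 3.1.2(2), the element $v_j$ lies in the subalgebra generated by $x_j,x_l$, and also in the one generated by $x_j,x_{l'}$. By Lemma 3.1.2(3), it is $0$ or $x_j^d$.

Hence $\beta_i(\bar\mu)=0$ for every $i$. By Lemma 3.4.2(2), the element $\alpha(\bar\mu)$ commutes with $\operatorname{gr}_1$, so it is zero. It follows that $v_j=\alpha(f_q)$.

By Lemma 3.2.1(3), the element $\alpha(f_q)$ maps to zero in the graded algebra of $\mathbb F_2[[\Delta^{\rm ab}]]$. That algebra is a polynomial ring, in which $x_j^d\ne0$. So $v_j=0$. Thus $\alpha$ vanishes on the spanning set of Lemma 3.2.2, a contradiction. ∎

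*Proof of Theorem 3.0.1.* By Proposition 3.4.1, the map $\psi$ descends to a homomorphism $\Pi_X=H_0/M\to\Pi_Y$ over $G$. Its geometric image $N$ is generated by $r-2$ elements, since $X$ has genus $r/2-1$.

Suppose that $N$ is not open in $\Delta$. If $N_{j+1}=N_j$, then $N=N_j$. So the groups $N_j$ decrease strictly, and $[\Delta:N_r]\geq2^r$. By Riemann–Hurwitz,
$$\dim N_r/N_{r+1}\ \ge\ 2+(2g-2)2^r-(r-2)\ >\ 2,$$
contradicting Lemma 3.3.1.

So the homomorphism is open. Pull it back along $G_K\to G$ and apply Theorem 3.1.1. ∎

*Proof of Theorem 1.0.3 and Corollary 1.0.4.* Theorem 3.0.1 with $\Sigma=\emptyset$ and no elliptic families shows that (1) implies (2).

Conversely, a nonconstant morphism $X\to Y$ makes $Y$ hyperelliptic and commutes with the involutions. So it sends $(t,\sqrt{F(t)})$ to a point with the same residue field, unless the image is a Weierstrass point. This gives (1).

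If $Y$ is the curve $w^2=\tilde F(t)$, then such a morphism has the form $(t,w)\mapsto(\phi(t),w/\eta(t))$. This gives the corollary. ∎

## 4. Curves with the same residue fields

Let $K/k$ be finite. Since $K(x)=K\cdot k(x)$, the relation $\mathcal L(X/k)\approx\mathcal L(Y/k)$ implies $\mathcal L(X/K)\approx\mathcal L(Y/K)$. We may therefore enlarge the ground field freely.

### 4.1. Hyperelliptic curves

*Proof of Theorem 1.0.2.* Choose $K$ over which both curves have rational points and both Jacobians have rational 2-torsion. We may also assume that each of the two curves that is geometrically a double cover of $\mathbb P^1$ has an equation $w^2=F(t)$ as in Theorem 1.0.3.

Suppose that $Y$ has genus at most 2. Then it has such an equation with $r\le6$. Theorem 1.0.3, with the roles of the curves exchanged, gives a nonconstant map $Y\to X$. So both curves have genus 2, and the map is an isomorphism.

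Suppose that $Y$ has genus at least 3. Theorem 1.0.3 gives a nonconstant map $X\to Y$. So $Y$ is hyperelliptic, and $X$ has genus at least 3. A second application gives a nonconstant map $Y\to X$. The genera are therefore equal, and both maps are isomorphisms. ∎

### 4.2. Curves of higher gonality

Let $X$ and $Y$ be as in Theorem 1.0.5, and let $f\colon X\to\mathbb P^1$ be the given map. It has monodromy group $S_m$, so it does not factor nontrivially. By the Castelnuovo–Severi inequality, it is the only map to $\mathbb P^1$ of degree less than $2m$, up to automorphisms of $\mathbb P^1$. So over every number field where $f$ is defined, all but finitely many points of $X$ of degree less than $2m$ are fibers of $f$, by [Fal94].

The next lemma uses the linear systems $|2D|$ in the manner of [AH91].

**Lemma 4.2.1.** *Over $\bar k$, the curve $Y$ has at most one map to $\mathbb P^1$ of degree less than $2m$, up to automorphisms of $\mathbb P^1$. If it exists, this map has degree $m$ and is simply branched. Every abelian translate in $W^m_Y$ has dimension at most 1.*

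*Proof.* By Hilbert irreducibility, a map $Y\to\mathbb P^1$ of degree $e\geq2$ gives infinitely many residue fields of degree $e$ over some number field. So if $e<2m$, then $e=m$. In particular, $Y$ has no double cover of $\mathbb P^1$, so its genus is at least 3. By [Fal83], it has finitely many points of degree less than $m$ over each number field. Hence $W_Y^{m-1}$ contains no positive dimensional abelian translate.

Let $\mathcal M$ be a base-point free line bundle of degree $2m$ with $h^0(\mathcal M)\ge3$. Suppose that it maps $Y$ onto its image with degree $e$. Projecting from a general point of the image gives a map to $\mathbb P^1$ of degree $2m-e$. So $e=m$, and the image is a conic. Therefore $h^0(\mathcal M)=3$, and $\mathcal M$ is the square of a pencil of degree $m$.

The product of two different pencils of degree $m$ has $h^0\ge4$. A line bundle of degree $m$ with $h^0\geq3$ gives a map of lower degree. So there is at most one map of degree $m$.

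Suppose that $z+B\subset W^m_Y$ is an abelian translate with $\dim B\geq2$. For $D\in z+B$, the system $|2D|$ contains the sums of effective representatives of $D+b$ and $D-b$, for $b\in B$. So it has dimension at least 2. A base point $P$ would give $z-P+B\subset W_Y^{m-1}$, so there is none. Thus $2D$ is the square of the unique pencil for every $D\in z+B$, which is impossible.

Finally, outside a fixed finite set of primes, inertia acts on the fibers of $f$ trivially or by a transposition [Bec91]. Suppose that the map on $Y$ has a branch point whose monodromy is not a transposition. Specialize at parameters that meet this point with multiplicity one at a large prime. By Hilbert irreducibility, we obtain infinitely many degree-$m$ fields of $Y$ whose inertia has that cycle type. These fields do not come from $f$, a contradiction. ∎

*Proof of Theorem 1.0.5.* Let $\tilde f$ be the map of Lemma 4.2.1, if it exists. Choose $K$ over which $f$, $\tilde f$ and all their branch points are defined, and choose coordinates in which $\infty$ is not a branch point. The discriminants of the fibers are given modulo squares by split squarefree polynomials $F$ and $\tilde F$ of even degree, whose roots are the branch points. Let $C$ and $\tilde C$ be the corresponding double covers of $\mathbb P^1$. The curve $C$ has genus at least 3.

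By Lemma 4.2.1 and [Fal94], all but finitely many degree-$m$ points of $Y$ over $K$ are fibers of $\tilde f$ or lie in finitely many families parametrized by elliptic curves. The discriminants along the latter form elliptic families in the sense of Section 2.1.

By Chebotarev's theorem, we can choose $\Sigma$ and $\Omega$ so that the fibers of $f$ over $K\cap\Omega$ are irreducible. Isomorphic fields have equal discriminants modulo squares. So all but finitely many of the classes $F(t)$ with $t\in K\cap\Omega$ are represented by $\tilde F$ or by one of these elliptic families. Proposition 2.1.1(5) then shows that $\tilde f$ exists.

In the same way, for a suitable open set $\tilde\Omega$, all but finitely many of the classes $\tilde F(t)$ with $t\in K\cap\tilde\Omega$ are represented by $F$. Theorem 3.0.1 gives a nonconstant map $\tilde C\to C$, so $\tilde C$ has genus at least 3. Applying Theorem 3.0.1 in the other direction gives a nonconstant map $C\to\tilde C$.

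Hence $C\cong\tilde C$, and the branch points of $f$ and $\tilde f$ agree up to an automorphism of $\mathbb P^1$. There are finitely many covers of degree $m$ with given branch points, which proves the last assertion. ∎
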